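\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{myth}{Theorem}[section]
\newtheorem{myle}{Lemma}[section]
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bth}{\boldsymbol{\theta}}
\newcommand{\bbeta}{\boldsymbol{\beta}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\qed}{\hfill$\square$}

\title{Dynamic quantile linear models in high dimension: the optimal filter and a distribution-free way to attain it}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The error of the optimal filter is determined for dynamic linear models with many independent Gaussian regressors and non-Gaussian observation errors. A variational formula expresses it through the entropy $H(v)$ of the observation error plus an independent $N(0,v)$ variable. For random walk coefficients with variance rate $w$, the steady-state error $V$ solves $H(V)=\min_x\{H(x)+w/(8x)\}$. A sequential procedure is then given that uses neither the error distribution nor the evolution equation, and that asymptotically reproduces the posterior mean and every predictive quantile of the Bayesian filter that knows both. Its cost per observation is linear in the number of regressors. The errors need only a bounded density and a logarithmic moment. The results cover time-invariant Gaussian dynamics started from a known state and, for log-concave errors, general Gaussian dynamics.
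\end{abstract}

\section{Introduction}

This paper joins two goals of time series analysis that usually compete: freedom from distributional assumptions, and optimal sequential inference. Gon\c{c}alves, Migon and Bastos \cite{GMB} introduced the dynamic quantile linear model (DQLM) to follow a changing quantile whatever the distribution of the response, and to do so sequentially in large problems. Following \cite{YM}, they use an asymmetric Laplace working likelihood, and following \cite{WHM}, they approximate the resulting filter by linear Bayes updates. Two questions remain. How accurate is the best filter under the true error distribution? Can that accuracy be reached quickly when the distribution is unknown?

In fixed dimension, Masreliez \cite{Mas} proposed to pass the innovations of a Kalman filter through a score function. Goggin \cite{Gog} proved a related filter optimal in a diffusion limit, for a known error density. In high dimension, standard particle filters collapse \cite{BBL}, and local versions rely on weak spatial interaction \cite{RvH}, which dense regressors do not have.

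More is known about static regression on many Gaussian regressors. The best convex loss for a known log-concave error density is found in \cite{BBEY}, and the Bayes risk for a known likelihood in \cite{BKMMZ}. Approximate message passing \cite{Ran,DM} attains this risk in some regimes and misses it in others. It has been applied to time-varying signals \cite{ZS,Kor} and analyzed for streaming data \cite{MKTZ}, change points \cite{ALGV} and serially dependent regressors \cite{TLB}. As far as we know, this literature neither gives the optimal filtering error for non-Gaussian observations nor attains it when the model is unknown.

We answer both questions for Gaussian regressors. The optimal error is given by a formula that extends the Yovits--Jackson formula \cite{YJ} of linear filtering. One procedure attains it without a working likelihood, a scale parameter or a discount factor. Thus there is no first-order price for being distribution-free.

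Several tools are borrowed. The procedure combines message passing with score matching \cite{Hyv} and the empirical Bayes regression of \cite{EM}. A known initial state plays the role of the seed in spatially coupled codes \cite{KRU,DJM}, and we exploit it by a sliding argument in the style of \cite{BN}. The lower bound adapts the area argument of \cite{MT}.

Section 2 specifies the model. Section 3 states the results on the exact filter and on the procedure. Section 4 evaluates the formula in examples, and Section 5 discusses its limits. The proofs are in Appendices A to C.

\section{The high-dimensional dynamic quantile linear model}

For $t=1,2,\ldots$, let
\begin{equation}\label{model}
y_t=\bF_t'\bth_t+\varepsilon_t,\qquad \bth_t=\bbeta(t/p),\qquad \bbeta=(\beta_1,\ldots,\beta_p)'.
\end{equation}
The regressors, errors and coefficients are mutually independent, and:
\begin{itemize}
\item[(i)] the $\bF_t$ are independent $N_p(\mathbf 0,\mathbf I/p)$ vectors;
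\item[(ii)] the $\varepsilon_t$ are independent copies of a variable $\varepsilon$ with a bounded density $q_0$ and $E\log(1+|\varepsilon|)<\infty$;
\item[(iii)] the $\beta_j$ are independent copies of a centered Gaussian process $\beta$ on $[0,\infty)$ that is locally H\"older continuous in mean square.
\end{itemize}
If the $\tau$-th quantile of $\varepsilon$ is zero, then $\bF_t'\bth_t$ is the conditional $\tau$-th quantile of $y_t$, as in the DQLM. We do not need this normalization. On the time scale $s=t/p$, each unit of time brings one observation per coefficient.

Throughout, at least one of the following conditions is assumed.
\begin{itemize}
\item[(A)] $\beta(s)=\int_0^s \mathbf k(s-x)'\,d\mathbf B(x)$ for a deterministic kernel $\mathbf k$ and a vector Brownian motion $\mathbf B$, with $\operatorname{Var}\beta(s)>0$ for $s>0$.
\item[(B)] The density $q_0$ is log-concave.
\end{itemize}
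Condition (A) covers levels, trends, seasonal and autoregressive components, and their sums, started from zero. It allows skewed, multimodal and Cauchy errors. Its basic case is the \emph{random walk model} $\beta=\sqrt w\,B$, in which $\bth_t\mid\bth_{t-1}\sim N_p(\bth_{t-1},w\mathbf I/p)$. Condition (B) includes the asymmetric Laplace distribution, and allows an unknown initial state and time-varying dynamics.

Let $\cD_t$ consist of $y_1,\ldots,y_{t-1}$ and $\bF_1,\ldots,\bF_t$. The \emph{exact filter} knows $q_0$ and the law of $\beta$. It reports $\hat\bth_t=E(\bth_t\mid\cD_t)$ and the conditional density $\pi_t$ of $y_t$ given $\cD_t$. Its error $p^{-1}E|\bth_t-\hat\bth_t|^2$ is also the mean squared error for the linear predictor $\bF_t'\bth_t$.

\section{Posterior inference in high dimension}

\subsection{The exact filter}

Let $Z\sim N(0,1)$ be independent of $\varepsilon$. Write $q_v$, $H(v)$ and $J(v)$ for the density, differential entropy and Fisher information of $\varepsilon+\sqrt v Z$. Put
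\[
H^*(r)=\sup_{v\ge0}\{H(v)-rv/2\}.
\]

The dynamics enter through a scalar Gaussian problem. For a bounded function $r\ge0$ with bounded support, let $\cV[r](s)$ be the variance of $\beta(s)$ given the whole process $dY=\sqrt r\,\beta\,ds+dW$, where $W$ is an independent Brownian motion. We call $r$ the \emph{intensity}. Define
\begin{align}
\cI_T(r)&=\frac12\int_0^T r(s)\,\cV[r1_{[0,s]}](s)\,ds,\label{duncan}\\
\Phi(T)&=\inf_r\Big\{\cI_T(r)+\int_0^T H^*(r(s))\,ds\Big\}.\nonumber
\end{align}
By \cite{Dun}, $\cI_T(r)$ is the mutual information between $\beta$ and $Y$ on $[0,T]$.

\begin{myle}\label{fixed}
For $a>0$, $\lambda\ge0$ and $T\ge0$, the equation
\begin{equation}\label{fp}
v=\cV\big[\{J(v+a)+\lambda\}1_{[0,T]}\big]\quad\text{on }[0,T]
\end{equation}
has exactly one solution $v_T^{a,\lambda}$, and $v_T^{a,\lambda}(s)$ is continuous in $(T,s)$. As $a\downarrow0$, the values $V_a(T)=v_T^{a,0}(T)$ decrease to a limit $V(T)$, and
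\begin{equation}\label{main}
\int_0^T H(V(s))\,ds=\Phi(T).
\end{equation}
\end{myle}

Since $H$ is strictly increasing, (\ref{main}) determines $V$ almost everywhere. In all integrals and limits that involve both $t$ and $s$, we take $t=\lceil sp\rceil$.

\begin{myth}\label{exact}
For every positive integer $T$, as $p\to\infty$:
\begin{itemize}
\item[(i)] $\displaystyle\int_0^T\big|p^{-1}E|\bth_t-\hat\bth_t|^2-V(s)\big|\,ds\to0$;
\item[(ii)] $\displaystyle\int_0^T E\big\|\pi_t-q_{V(s)}(\cdot-\bF_t'\hat\bth_t)\big\|_{L^1}\,ds\to0$;
\item[(iii)] the log marginal likelihood satisfies $p^{-1}E\sum_{t\le Tp}\log\pi_t(y_t)\to-\Phi(T)$.
\end{itemize}
\end{myth}

Under (A), the steady state requires only a scalar minimization. For a constant $r>0$, let $P(r)=\lim_{s\to\infty}\cV[r1_{[0,s]}](s)$ be the steady-state variance of the classical linear filter, possibly infinite.

\begin{myth}\label{steady}
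Under (A), $V$ is nondecreasing and, with $H(\infty)=\infty$,
\begin{equation}\label{ks}
H(V(\infty))=\inf_{r>0}\{rP(r)/2+H^*(r)\}.
\end{equation}
In the random walk model,
\begin{equation}\label{rw}
H(V(\infty))=\min_{x>0}\Big\{H(x)+\frac{w}{8x}\Big\},
\end{equation}
and $V$ takes each value $b\in(0,V(\infty))$ at the time
\begin{equation}\label{transient}
\int_0^b\frac{dx}{\sqrt{w^2-8wx\{H(b)-H(x)\}}}.
\end{equation}
\end{myth}

Lemma \ref{fixed} and Theorem \ref{steady} are proved in Appendix A, and Theorem \ref{exact} in Appendix C.

\subsection{A distribution-free sequential procedure}

Fix linearly independent $\varphi_1,\varphi_2,\ldots\in C_c^\infty(\mathbb R)$ whose span is dense in $C_c^\infty(\mathbb R)$ for the norm $\sup|\varphi|+\sup|\varphi'|$. The procedure has one accuracy parameter, an integer $N\ge2$. Put $h=1/N$ and $\alpha=1/\log N$.

Block $i$ consists of the times $t$ with $t/p\in I_i=((i-1)h,ih]$. Let $\bX_i$ be its matrix of regressors. Let $\tilde{\mathbf y}_i$ be its vector of responses, with independent $N(0,\alpha)$ noise added once to each entry. The block carries an estimate $\bfm_i\in\mathbb R^p$, a pseudo-observation $\bu_i\in\mathbb R^p$ with variance $d_i$, and a vector of scores $\bg_i$. When block $k$ is complete, step $k$ is carried out:
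\begin{itemize}
\item[(1)] Set $\bfm_k=\bfm_{k-1}$, with $\bfm_0=\mathbf 0$, and set $\bg_k=\mathbf 0$ and $\Omega_{kk}=0$.
\item[(2)] For each of the latest $N^2$ blocks $i$:
\begin{itemize}
\item[(i)] form the residuals $\mathbf z=\tilde{\mathbf y}_i-\bX_i\bfm_i+\Omega_{ii}\bg_i$;
\item[(ii)] find $\psi\in\operatorname{span}(\varphi_1,\ldots,\varphi_N)$ maximizing the average of $2\psi'-\psi^2$ over the entries of $\mathbf z$, and call the maximum $r_i$;
\item[(iii)] set $d_i=1/(hr_i)$, $\bg_i=d_i\psi(\mathbf z)$ and $\bu_i=\bfm_i+\bX_i'\bg_i$.
\end{itemize}
\item[(3)] Let the columns of $\mathbf U$ be the $\bu_i$ of the latest $2N^2$ blocks. Compute $\boldsymbol\Omega=\mathbf I-(\mathbf U'\mathbf U/p)^{-1}\operatorname{diag}(d_i)$, and take the columns of $\mathbf U\boldsymbol\Omega$ as the new $\bfm_i$.
\item[(4)] For $t$ in block $k+1$, report $\tilde\bth_t=\bfm_k$. Forecast the $\tau$-th quantile of $y_t$ by $\widetilde Q_t(\tau)$, defined as $\bF_t'\tilde\bth_t$ plus the empirical $\tau$-th quantile of the forecast errors $y_l-\bF_l'\tilde\bth_l$ of block $k$.
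\end{itemize}
The outputs are zero in the first block, and also if a required inverse fails to exist. Step (2)(ii) is a linear system of order $N$, and its solution makes the averages of $\psi'$ and $\psi^2$ both equal to $r_i$. The quantile forecasts never cross. For fixed $N$, the updates cost $O(p)$ amortized operations per observation and use $O(p^2)$ memory, at any horizon. A Kalman update costs order $p^2$.

\begin{myth}\label{universal}
Fix a positive integer $T$. For all large $N$, and each $s\in(0,T)$ that is not a multiple of $h$, the error $p^{-1}|\bth_t-\tilde\bth_t|^2$ converges in probability to a constant $e_N(s)$ as $p\to\infty$. Moreover:
\begin{itemize}
\item[(i)] the procedure reproduces the exact filter: $\int_0^T|e_N-V|\to0$ as $N\to\infty$, and
\[
\lim_{N\to\infty}\limsup_{p\to\infty}\int_0^T E\min\{1,\,p^{-1}|\tilde\bth_t-\hat\bth_t|^2\}\,ds=0;
\]
\item[(ii)] all its quantile forecasts are calibrated conditionally on the whole past:
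\[
\lim_{N\to\infty}\limsup_{p\to\infty}\int_0^T E\sup_{0<\tau<1}\Big|\int_{-\infty}^{\widetilde Q_t(\tau)}\pi_t(y)\,dy-\tau\Big|\,ds=0;
\]
\item[(iii)] in the random walk model, $N$ need not grow with the horizon: for all large $N$ the limits $e_N(s)$ exist at every horizon, and
\[
\limsup_{N\to\infty}\,\limsup_{s\to\infty}e_N(s)\le V(\infty).
\]
\end{itemize}
\end{myth}

The proof occupies Appendices B and C.

\section{Applications}

We evaluate (\ref{rw}) in three cases.

\subsection{Normal errors}

If $\varepsilon\sim N(0,\sigma^2)$, then $H(x)=\frac12\log(\sigma^2+x)$ up to a constant, so
\begin{equation}\label{gauss}
V(\infty)=(\sigma^2+x_*)e^{w/(4x_*)}-\sigma^2,\qquad x_*=\frac{w+\sqrt{w^2+16w\sigma^2}}{8}.
\end{equation}
This tends to $ew/4$ as $\sigma\to0$ and behaves like $\sigma\sqrt w$ as $\sigma\to\infty$. The error of a linear filter depends only on second moments. Hence (\ref{gauss}) is also the error of the best linear filter for any centered errors of variance $\sigma^2$.

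\subsection{Gross errors}

Let $\varepsilon\sim(1-\gamma)N(0,\sigma^2)+\gamma N(0,L^2)$, with any $\gamma\in(0,1)$. As $L\to\infty$, the mixture label becomes identifiable from $\varepsilon+\sqrt xZ$, and $H(x)-H(0)\to\frac{1-\gamma}{2}\log(1+x/\sigma^2)$ locally uniformly. Thus $V(\infty)$ tends to (\ref{gauss}) with $w/(1-\gamma)$ in place of $w$. This is the error that results from deleting the outliers. The procedure attains it without being told that outliers exist, whereas the error of the best linear filter diverges.

\subsection{Multimodal errors}

The stationary points in (\ref{rw}) solve $4x^2J(x)=w$. For log-concave errors there is only one, because $xJ(x)$ is nondecreasing (Appendix A). For errors concentrated near a long arithmetic progression, $x^2J(x)$ is not monotone and there can be several. In static regression, message passing can stop at the wrong stationary point \cite{BKMMZ}. Here Theorem \ref{universal} shows that the procedure attains the error given by the global minimum.

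\section{Conclusions}

For the model (\ref{model}), we have found the limiting error, predictive distribution and expected log marginal likelihood of the exact filter. One sequential procedure matches its estimates and quantile forecasts without knowing the error distribution or the dynamics.

The results are asymptotic, with $p\to\infty$ taken first, and they give no rate in $p$ or $N$. The regressors are Gaussian, and the errors are identically distributed, so different quantiles share their slopes. Nothing is claimed when both (A) and (B) fail. That case contains static regression with arbitrary errors, where the fixed point need not be unique. Correlated regressors and quantile-specific slopes are natural next problems.

\section*{Appendix A: Proofs of Lemma \ref{fixed} and Theorem \ref{steady}}

\subsection*{Preliminary facts}

Write $\|\cdot\|$ for the $L^2$ norm of a random variable. Gaussian conditioning is linear regression, so
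\begin{equation}\label{lin}
\cV[r](s)=\min_\omega\Big\{\Big\|\beta(s)-\int\omega\beta\Big\|^2+\int\frac{\omega^2}{r}\Big\},
\end{equation}
where $\omega$ vanishes wherever $r$ does. Hence $\cV[r]$ is nonincreasing in $r$, is positive where $\operatorname{Var}\beta$ is, and satisfies $\cV[r/c]\le c\cV[r]$ for $c\ge1$. Also,
\[
|\cV[r](s)^{1/2}-\cV[r](x)^{1/2}|\le\|\beta(s)-\beta(x)\|,
\]
so the functions $\cV[r]$ are equicontinuous on bounded intervals. Let $C_r$ be the conditional covariance, which is continuous. For intensities on $[0,T]$, the derivatives in a direction $\delta$ are
\begin{equation}\label{der}
\partial_\delta\cV[r](s)=-\int C_r(s,x)^2\delta(x)\,dx,\qquad
\partial_\delta\cI_T(r)=\frac12\int\cV[r]\,\delta .
\end{equation}
The kernel $C_r^2$ is positive semidefinite, so $\cI_T$ is concave.

Write $\ent$ for differential entropy. If $f$ is the Cauchy density, then $\ent(Y)=-E\log f(Y)-\mathrm{KL}(Y\|f)$, and the divergence is lower semicontinuous. Suppose that $R_n$ and $R$ are independent of $\varepsilon$, that $R_n\to R$ in law, and that $ER_n^2$ is bounded. Then $\log f(\varepsilon+R_n)$ is uniformly integrable, so
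\begin{equation}\label{usc}
\limsup_n\ent(\varepsilon+R_n)\le\ent(\varepsilon+R).
\end{equation}
These entropies are at least $H(0)>-\infty$, and are bounded above in terms of $ER_n^2$. In particular, $H$ is finite and $\eta_a=H(a)-H(0)\to0$ as $a\downarrow0$.

For $v>0$, let $\psi_v=-q_v'/q_v$. With expectations under $q_v$, the classical heat flow identities are
\begin{equation}\label{heat}
H'=\frac J2,\qquad J=E\psi_v'=\sup_{\psi\in C_c^\infty}E(2\psi'-\psi^2),\qquad J'=-E(\psi_v')^2<0.
\end{equation}
No further moments are needed for them, since each ratio $q_v^{(n)}/q_v$ is a conditional expectation of a polynomial in $Z$. Thus $H$ is increasing and concave.

\subsection*{Uniqueness}

Put $j(x)=J(x+a)+\lambda$. Work on a bounded time interval, on which $\operatorname{Var}\beta\le M$. The right side of (\ref{fp}) is nondecreasing in $v$. Iterating it from $0$ and from $M$ gives, with uniform convergence, a least solution $v_T^-$ and a greatest solution $v_T^+$. Every supersolution lies above $v_T^-$, and every subsolution lies below $v_T^+$.

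\emph{Case (B).} The density $q_x$ is log-concave, so $0\le\psi_x'\le1/x$. By (\ref{heat}), $J'\ge-J/x$, that is, $xJ(x)$ is nondecreasing. Suppose that $c=\sup j(v_T^-)/j(v_T^+)$ exceeds $1$, and put $c'=(cM+a)/(M+a)<c$. Then $j(cx)\ge j(x)/c'$ for $x\in[0,M]$. But $j(v_T^+)\ge j(v_T^-)/c$ gives $v_T^+\le cv_T^-$, whence $j(v_T^+)\ge j(v_T^-)/c'$. This contradicts the definition of $c$. So $c=1$ and $v_T^+=v_T^-$.

\emph{Case (A).} Conditioning on $\mathbf B$ up to a time $\delta>0$ shows that
\begin{equation}\label{shift}
\cV[r](s+\delta)\ge\cV[r(\cdot+\delta)](s).
\end{equation}
For $s\le T$ and either sign, it follows that
\begin{equation}\label{sand}
v^\pm_{T+\delta}(s)\le v^\pm_T(s)\le v^\pm_{T+\delta}(s+\delta).
\end{equation}
For the minus sign, $v_T^-$ extended by $M$ is a supersolution at horizon $T+\delta$, and $v^-_{T+\delta}(\cdot+\delta)$ is one at horizon $T$. For the plus sign, $v^+_{T+\delta}$ is a subsolution at horizon $T$, and $v_T^+(\cdot-\delta)$ extended by $0$ is one at horizon $T+\delta$. By (\ref{sand}) and equicontinuity, $v_T^\pm(s)$ is continuous in $(T,s)$.

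Fix $\delta$, and let $u_T=v^-_{T+\delta}(\cdot+\delta)$. We claim that $v_T^+<u_T$ on $[0,T]$ for every $T$. The inequality holds at $s=0$, where $v_T^+$ vanishes. If the claim fails, there is a first $T$ at which it fails. Then $v_T^+\le u_T$, and there is a first point $s_0>0$ of equality. The intensity $j(v_T^+)$ is at least $j(u_T)$, and is strictly larger on $[0,s_0)$. The conditional covariance is positive near $(s_0,s_0)$, so (\ref{der}) gives
\[
v_T^+(s_0)<\cV[j(u_T)1_{[0,T]}](s_0)\le u_T(s_0),
\]
a contradiction. Letting $\delta\downarrow0$ in the claim gives $v_T^+\le v_T^-$.

In both cases, continuity in $(T,s)$ follows from uniqueness, (\ref{der}) and the Arzel\`a--Ascoli theorem. Monotonicity in $a$ follows by comparing the iterations.

\subsection*{The variational identity}

Let $H_a^*(r)=\sup_{v\ge0}\{H(v+a)-rv/2\}$, and define
\[
\Phi_a(T,\lambda)=\inf_r\Big\{\cI_T(r+\lambda)+\int_0^TH_a^*(r)\Big\}.
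\]
For fixed $v\ge0$, the function $r\mapsto rv/2+H_a^*(r)$ has minimum $H(v+a)$, attained at $r=J(v+a)$. By (\ref{der}) and the concavity of $\cI_T$, replacing $r$ by $J(\cV[(r+\lambda)1_{[0,T]}]+a)$ therefore does not increase the objective. From any start, these iterates are squeezed between the two monotone iterations and converge uniformly. Hence $J(v_T^{a,\lambda}+a)$ is a minimizer.

Extend this minimizer as a constant beyond $T$ and hold it fixed. The objective is then an upper bound for $\Phi_a$ that is exact at $(T,\lambda)$. It is continuously differentiable in each variable, with locally uniform bounds on the derivatives. So $\Phi_a$ is locally Lipschitz, and its derivatives, where they exist, are those of this upper bound. By (\ref{duncan}) and (\ref{der}),
\begin{align}
\Phi_a(T,0)&=\int_0^TH(V_a(s)+a)\,ds,\label{areaT}\\
\Phi_a(T,\Lambda)-\Phi_a(T,0)&=\frac12\int_0^\Lambda\!\int_0^Tv_T^{a,\lambda}(s)\,ds\,d\lambda.\label{areaL}
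\end{align}
Concavity of $H$ gives $H^*\le H_a^*\le H^*+\eta_a$, so
\begin{equation}\label{close}
\Phi(T)\le\Phi_a(T,0)\le\Phi(T)+T\eta_a.
\end{equation}
Letting $a\downarrow0$ in (\ref{areaT}) proves (\ref{main}). \qed

\subsection*{Theorem \ref{steady}}

By (\ref{sand}), $V_a$ is nondecreasing, and so is $s\mapsto v_T^{a,0}(s)$. By (\ref{shift}) and (\ref{duncan}), $\cI_\ell(r)/\ell$ increases to $rP(r)/2$ as $\ell\to\infty$, for each constant $r>0$. Constant intensities therefore give
\begin{equation}\label{ssa}
H(V_a(\infty)+a)=\lim_{T\to\infty}\frac{\Phi_a(T,0)}{T}\le\inf_{r>0}\{rP(r)/2+H_a^*(r)\}.
\end{equation}

For the reverse inequality, take $T=n\ell$ and cut $[0,T]$ into $n$ intervals of length $\ell$. The minimizing intensity is monotone with values in $[0,J(a)]$, so its oscillations on these intervals sum to at most $J(a)$. By (\ref{shift}), $\cI_T$ is at least the sum of the values of $\cI_\ell$ at the translated pieces. Replace each piece by its mean. This changes that sum by at most a constant independent of $n$, by (\ref{der}), and does not increase $\int H_a^*$, by convexity. The limit in (\ref{ssa}) is thus at least
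\[
\min_{0\le r\le J(a)}\{\cI_\ell(r)/\ell+H_a^*(r)\}.
\]
These functions of $r$ are lower semicontinuous on a compact set, increase with $\ell$, and are infinite at $0$. Letting $\ell\to\infty$ gives equality in (\ref{ssa}). Now (\ref{close}) and (\ref{main}) give (\ref{ks}), and also $V_a(\infty)\to V(\infty)$.

In the random walk model, $P(r)=\sqrt{w/r}$, so $rP(r)/2=\min_{x>0}\{w/(8x)+rx/2\}$. Minimizing first over $r$ gives (\ref{rw}).

Finally, fix $0<b<V(\infty)$ and solve
\[
v'=\sqrt{w^2-8wv\{H(b+a)-H(v+a)\}},\qquad v(0)=0,
\]
up to the time $T_a$ at which $v=b$. By concavity, the radicand is at least that in (\ref{transient}), which is positive on $[0,b]$ by (\ref{rw}). With $r=J(v+a)$, differentiation gives $v''=(v'^2-w^2)/(2v)+2wvr$. Hence $A=2wv/(w+v')$ and $D=(w-v')/(2wv)$ satisfy
\[
A'=w-rA^2,\quad A(0)=0,\qquad -D'=r-wD^2,\quad D(T_a)=0,
\]
and $1/v=1/A+D$. These are the forward and backward Riccati equations for the smoothing variance at intensity $r$. So $v$ solves (\ref{fp}) with $\lambda=0$, and $V_a(T_a)=b$. As $a\downarrow0$, $T_a$ tends to (\ref{transient}). Since $0\le V_a(T+\delta)-V_a(T)\le w\delta$, the last assertion follows. \qed

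\section*{Appendix B: The limit of the procedure}

We also analyze an auxiliary version with side information $\cS_\lambda$, in which each $\beta_j$ is observed at intensity $\lambda$. For $\lambda>0$, this version appends one column per block to $\mathbf U$ in step (3). The column is the average of $\bbeta$ over $I_i$ plus Gaussian noise of known variance $1/(h\lambda)$, as computed from $\cS_\lambda$. The actual procedure has $\lambda=0$.

\subsection*{Reduction to a scalar recursion}

In the scalar recursion, $\bfm_i$ and $\bu_i$ become Gaussian variables $m_i$ and $u_i$. For $s\in I_i$, put $e(s)=\|\beta(s)-m_i\|^2$, and let $z_s$ have density $q_{\alpha+e(s)}$. Step (2) computes $\psi$ and $r_i$ from the average of these densities over $I_i$, and sets
\begin{equation}\label{scalar}
u_i=\bar\beta_i+\sqrt{d_i}\,\zeta_i,\qquad \bar\beta_i=d_i\int_{I_i}E\psi'(z_s)\,\beta(s)\,ds.
\end{equation}
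The current $\zeta_i$ are standard normal, independent of each other, of $\beta$ and of the side information. The weights in $\bar\beta_i$ integrate to one. In step (3), $\mathbf U'\mathbf U/p$ becomes a covariance matrix, and $m_i$ becomes the $L^2$ projection of $\bar\beta_i$ on the retained pseudo-observations.

\medskip\noindent\textbf{Lemma B.1} \emph{Fix $N$ and finitely many steps, and suppose that all $r_i$ in the scalar recursion are positive. Then, at each stage, $p^{-1}|\bbeta(s)-\bfm_i|^2\to\|\beta(s)-m_i\|^2$ in probability for every $s$.}

\medskip\noindent\emph{Proof.} We use the state evolution theorem of \cite[Theorem 1 and Section 3.5]{JM}, in its form with memory and side variables; see also \cite{GB} and \cite[Section 2.1]{WZF}. It reads as follows.

Let $\bX$ be $n\times p$ with independent $N(0,1/p)$ entries, and let $n/p\to\kappa\in(0,\infty)$. Attach side variables to its rows and columns, independent of $\bX$, whose empirical laws converge with all moments. Consider finitely many iterations
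\[
\mathbf x^l=\bX\mathbf f^l-\sum_{k<l}E(\partial_kf_l)\,\bg^k,\qquad
\mathbf c^l=\bX'\bg^l-\kappa\sum_{k\le l}E(\partial_kg_l)\,\mathbf f^k.
\]
Here $\mathbf f^l=f_l(\mathbf c^1,\ldots,\mathbf c^{l-1})$ and $\bg^l=g_l(\mathbf x^1,\ldots,\mathbf x^l)$, for Lipschitz functions that act entrywise and may depend on the side variables. Then the joint empirical laws converge in probability, with second moments. The limits $(x^l)$ and $(c^l)$ are centered Gaussian, independent of the side variables, with covariances $E(f_kf_l)$ and $\kappa E(g_kg_l)$. All expectations refer to these limits.

First modify the data. Split each block into $L$ equal cells, hold $\bbeta$ constant on each cell, and truncate $\varepsilon_t$ at $\pm L$. In the procedure, use the deterministic $\psi$, $d_i$ and $\boldsymbol\Omega$ of the correspondingly modified scalar recursion. Stack the $\bX_i$ into $\bX$. The row side variables are the errors, the added noise and the cell labels. The column side variables are the cell values $\bbeta^{(k)}$ and the appended columns.

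For the first iterations, take $\mathbf f^k=\bbeta^{(k)}$ and $\bg^k=\mathbf 0$. These generate the linear predictors. Each update of a block $i$ is one further iteration $l$, with $\mathbf f^l=\bfm_i$, and with $\bg^l$ equal to the new $\bg_i$ on block $i$ and zero elsewhere.

Inductively, $\bfm_i$ is linear in the side variables and in the latest $\mathbf c$ of each block. The coefficient of its own block's $\mathbf c$ is $\Omega_{ii}$. On block $i$, we thus have $\mathbf x^l=\bX_i\bfm_i-\Omega_{ii}\bg_i$ with the old $\bg_i$, so that $\mathbf z=\tilde{\mathbf y}_i-\mathbf x^l$. The residuals therefore have the laws of the $z_s$. The second recursion becomes
\[
\mathbf c^l=\bX_i'\bg_i+\bfm_i-\sum_k\gamma_k\bbeta^{(k)},\qquad \gamma_k=d_i\int_{\text{cell }k}E\psi'(z_s)\,ds,
\]
where the sum runs over the cells of block $i$, and we used $\sum_k\gamma_k=1$. So $\bu_i=\sum_k\gamma_k\bbeta^{(k)}+\mathbf c^l$. The variance of $c^l$ is $d_i^2hr_i=d_i$. The variables $c^l$ of different blocks are independent, since their $\bg^l$ have disjoint supports. This is (\ref{scalar}).

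It remains to remove the modification. The average of $\min\{1,(y_t-y_t^{\rm mod})^2\}$ has expectation tending to zero as $L\to\infty$, uniformly in $p$. The updates use the responses only through the bounded Lipschitz functions $\varphi_l$ and $\varphi_l'$, and the operator norm of $\bX$ is bounded in probability. The fitted coefficients are continuous functions of empirical averages near their limits. Indeed, the Gram matrix of the $\varphi_l$ is nonsingular under a positive density, the $r_i$ are positive, and the covariance of the pseudo-observations is at least $\operatorname{diag}(d_i)$.

Induction over the finitely many operations now gives two conclusions. The modified scalar recursion converges to the original one as $L\to\infty$. The modified and actual vectors $\bfm_i,\bu_i,\bg_i$ differ by $o_P(\sqrt p)$ as $p\to\infty$ and then $L\to\infty$. Mean-square continuity of $\beta$ completes the proof. \qed

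\subsection*{Following the fixed point}

\noindent\textbf{Lemma B.2} \emph{Fix $a>0$, $\lambda\ge0$ and a positive integer $T$. For large $N$, all $r_i$ in the scalar recursion up to step $TN$ are positive. After step $k$, we have $e(s)\le v_{kh}^{a,\lambda}(s)+o(1)$ as $N\to\infty$, uniformly in $0<s\le kh\le T$.}

\medskip\noindent\emph{Proof.} Write $v_S=v_S^{a,\lambda}$, and choose $M$ with $v_S+a\le M$ for all $S\le T$. Take $N>T$, so that every block is updated at every step.

\emph{The score step.} Let $x\in[0,M]$. The supremum in (\ref{heat}) under $q_x$ is at least $J(x+a/4)$. For $x=0$ this follows by convolving test functions with $N(0,a/4)$ and using Jensen's inequality. Hence some $\psi$ in the span of the $\varphi_l$ gives a value strictly above $J(x+a/2)$. The strict inequality persists under small changes in either occurrence of $x$. By compactness, there is $\gamma>0$ such that, for all large $N$ and all $x\in[0,M]$,
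\begin{equation}\label{score}
\sup_{s\in I_i}|\alpha+e(s)-x|\le\gamma\quad\Longrightarrow\quad r_i\ge J(x+a/2).
\end{equation}

\emph{The regression step.} Suppose that $r_i\ge J(M+a)$. Gaussian integration by parts gives $|E\psi'(z_s)|\le\{E\psi(z_s)^2/\alpha\}^{1/2}$. The weights in (\ref{scalar}) therefore have absolute integral at most $(\alpha r_i)^{-1/2}$. By H\"older continuity, for some $C,\vartheta>0$,
\[
\sup_{s\in I_i}\|\bar\beta_i-\beta(s)\|\le\epsilon_N:=CN^{-\vartheta}\sqrt{\log N}.
\]
If $\lambda>0$, combine the two pseudo-observations of each block with weights proportional to their precisions. The same bound holds for the combination, whose noise variance is $1/\{h(r_i+\lambda)\}$.

Let $\rho$ be an intensity supported on the retained blocks, with $\rho\le r_i+\lambda$ on each $I_i$. Let $\omega$ attain the minimum in (\ref{lin}) for $\cV[\rho](s)$, and give the pseudo-observation of block $i$ the weight $\int_{I_i}\omega$. By Cauchy--Schwarz, the resulting estimator has noise variance at most $\int\omega^2/\rho$. Its signal part is within $\epsilon_N\int|\omega|$ of $\int\omega\beta$, and $(\int|\omega|)^2\le\cV[\rho](s)\int\rho$. Since $m_i$ is the best linear estimator of $\bar\beta_i$, after step (3) we have
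\begin{equation}\label{reg}
\sqrt{e(s)}\le\sqrt{\cV[\rho](s)}\,\Big\{1+\epsilon_N\Big(\int\rho\Big)^{1/2}\Big\}+2\epsilon_N .
\end{equation}

\emph{Induction.} Suppose that $e\le v_{kh}+a/4$ after step $k$. By uniform continuity of $v_S(s)$ and of $\beta$, for large $N$ each block $i\le k+1$ enters its next update with
\[
x_i:=e(ih)\le\inf_{I_i}v_{(k+1)h}+a/2,\qquad \sup_{I_i}|\alpha+e-x_i|\le\gamma .
\]
This also holds for $k=0$, since $m_1=0$ and $v_0(0)=\operatorname{Var}\beta(0)$. By (\ref{score}), $r_i\ge J(v_{(k+1)h}+a)$ on $I_i$. Apply (\ref{reg}) with $\rho=J(v_{(k+1)h}+a)+\lambda$ on $[0,(k+1)h]$. Equation (\ref{fp}) gives $e\le v_{(k+1)h}+O(\epsilon_N)$, with a constant independent of $k$. This closes the induction. \qed

\medskip
Lemmas B.1 and B.2 show that $e_N$ exists, is bounded on $(0,T)$ uniformly in large $N$, and satisfies $e_N\le V_a+o(1)$ for every $a>0$. Hence
\begin{equation}\label{upper}
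\limsup_{N\to\infty}e_N(s)\le V(s)\quad\text{for almost every }s.
\end{equation}

\subsection*{Theorem \ref{universal}(iii)}

Fix $a>0$. Put $\lambda=0$, $j(x)=J(x+a)$ and $M=V_a(\infty)+a$, which is finite. Take $\delta$ small and $\ell$ large. The function $v=v_{T_0}^{a,0}$ is nondecreasing and bounded by $M$. So for a large integer $T_0$, there is an interval $[s_0-\ell,s_0+\ell]\subset[0,T_0]$ on which $j(v)$ varies by a factor of at most $1+\delta$. For $S\ge T_0$ and $s\le S$, set
\[
v_S^*(s)=v(s^*),\qquad s^*=\max(s_0,\,s-S+T_0).
\]
This family is uniformly continuous in $(S,s)$, and $v^*_{T_0}\ge v$.

Let $\rho$ equal $j(v_S^*)$ on $[s-\ell,s+\ell]\cap[0,S]$ and zero elsewhere. We claim that
\begin{equation}\label{local}
\cV[\rho](s)\le(1+\delta)(1+C/\ell)\,v_S^*(s),
\end{equation}
where $C$ depends only on $w$ and $j(M)$. For Brownian motion, the conditional precision has the representation
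\[
1/\cV[\rho](s)=\min\Big\{\int(f'^2/w+\rho f^2):\ f(0)=0,\ f(s)=1\Big\}.
\]
Extend a minimizer by zero to negative times, multiply it by $(1-|\cdot-s|/\ell)_+$, and translate $s$ to $s^*$. The result is admissible in the same problem for $1/v(s^*)$ on $[0,T_0]$. Since $\rho\ge j(M)$ on its support, the multiplication increases the energy on that support by a factor of at most $1+C/\ell$. At corresponding points $j(v)\le(1+\delta)\rho$, by the choice of $s_0$. This proves (\ref{local}).

Choose $\delta$ and $\ell$ so that the right side of (\ref{local}) is at most $v_S^*(s)+a/8$. Take $N>T_0+\ell+1$ and large. Lemma B.2 applies up to time $T_0$. After that, repeat its induction with $v_S^*$ in place of $v_S$, on the blocks still being updated, using the local intensity $\rho$ in (\ref{reg}).

Two observations justify this. A block that is no longer updated keeps the bound $r_i\ge j(v(s_0))$, because $v_S^*$ equals $v(s_0)$ there from its last update onward. Also, all blocks within distance $\ell$ of an updated block are retained. No constant depends on $S$, so $e_N(s)\le V_a(\infty)+a$ for all $s>T_0$. Now let $a\downarrow0$. \qed

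\section*{Appendix C: Proofs of Theorems \ref{exact} and \ref{universal}}

The noise added by the procedure is independent of the model, so we may include it in $\cD_t$. In this appendix, we project the outputs of the procedure, and of its auxiliary version, onto a ball of radius $C\sqrt p$. By Appendix B, for a large $C$ independent of $N$ this changes nothing with probability tending to one. The errors then also converge in expectation.

\subsection*{A lower bound on the entropy}

Let $\mathbf y$ and $\bX$ contain the first $Tp$ responses and regressors, and put
\[
\mathcal E_p=p^{-1}\sum_{t\le Tp}\ent(y_t\mid\cD_t).
\]
By the chain rule, $p\{\mathcal E_p-TH(0)\}=I(\bbeta;\mathbf y\mid\bX)$. Let $\cS_\Lambda$ be the side information on $[0,T]$. It is independent of $(\mathbf y,\bX)$ given $\bbeta$, so
\[
I(\bbeta;\mathbf y\mid\bX)\ge I(\cS_\Lambda;\mathbf y\mid\bX)=p\,\cI_T(\Lambda)-I(\bbeta;\cS_\Lambda\mid\mathbf y,\bX).
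\]
For any signal of finite energy in white noise, the derivative of the mutual information in the intensity is half the integrated smoothing error \cite{GSV}. Applied conditionally on $(\mathbf y,\bX)$, this gives
\[
I(\bbeta;\cS_\Lambda\mid\mathbf y,\bX)=\frac12\int_0^\Lambda\!\int_0^TE\big|\bbeta(s)-E\{\bbeta(s)\mid\mathbf y,\bX,\cS_\lambda\}\big|^2ds\,d\lambda .
\]
The conditional mean is at least as accurate as the auxiliary procedure. By Lemmas B.1 and B.2, the integrand divided by $p$ has upper limit at most $v_T^{a,\lambda}(s)$. It is also bounded by $\operatorname{Var}\beta(s)$. Fatou's lemma and (\ref{areaL}) yield
\[
\liminf_p\mathcal E_p\ge TH(0)+\cI_T(\Lambda)-\Phi_a(T,\Lambda)+\Phi_a(T,0).
\]
Use the constant intensity $J(a)$ in the definition of $\Phi_a$. Since $H_a^*(J(a))=H(a)$ and $\cI_T$ is concave,
\[
\Phi_a(T,\Lambda)\le\cI_T(\Lambda)+\frac{J(a)}2\int_0^T\cV[\Lambda1_{[0,T]}]+TH(a).
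\]
The integral tends to zero as $\Lambda\to\infty$, by (\ref{lin}). Letting $\Lambda\to\infty$ and then $a\downarrow0$, we obtain
\begin{equation}\label{lower}
\liminf_p\mathcal E_p\ge\Phi(T)=\int_0^TH(V).
\end{equation}

\subsection*{Matching the two bounds}

Put $R_t=\bF_t'(\bth_t-\tilde\bth_t)$, and let $\xi_t=\varepsilon_t+R_t$ be the forecast error. Given $\bth_t-\tilde\bth_t$, the variable $R_t$ is centered normal with variance $p^{-1}|\bth_t-\tilde\bth_t|^2$. Since $v\mapsto q_v$ is continuous in $L^1$, the density of $\xi_t$ converges in $L^1$ to $q_{e_N(s)}$. Translation invariance of entropy gives
\[
\ent(\xi_t)=\ent(y_t\mid\cD_t)+I(\xi_t;\cD_t).
\]
By (\ref{usc}) and Fatou's lemma,
\begin{equation}\label{match}
\limsup_p\Big\{\mathcal E_p+\int_0^TI(\xi_t;\cD_t)\,ds\Big\}\le\int_0^TH(e_N).
\end{equation}
By (\ref{upper}), the right side has upper limit at most $\Phi(T)$ as $N\to\infty$. Comparison with (\ref{lower}) has three consequences.

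First, $\mathcal E_p\to\Phi(T)$, which is Theorem \ref{exact}(iii).

Second, $\int H(e_N)\to\int H(V)$. Together with (\ref{upper}) and the strict monotonicity of $H$, this gives $e_N\to V$ in $L^1(0,T)$.

Third, let $\Delta_t$ be the total variation distance between the conditional law of $\xi_t$ given $\cD_t$ and its unconditional law. By (\ref{match}) and Pinsker's inequality,
\begin{equation}\label{tv}
\lim_{N\to\infty}\limsup_{p\to\infty}\int_0^TE\Delta_t\,ds=0.
\end{equation}

\subsection*{Posterior means}

For all small $\omega>0$, we have $|Ee^{i\omega\varepsilon}|\ge1/2$. The error $\varepsilon_t$ is independent of $(R_t,\cD_t)$, and $R_t$ is symmetric. Comparing the conditional and unconditional characteristic functions of $\xi_t$ therefore gives $|E(\sin\omega R_t\mid\cD_t)|\le4\Delta_t$. Since $|x-\sin x|\le x^2$,
\[
E|\bF_t'(\hat\bth_t-\tilde\bth_t)|=E|E(R_t\mid\cD_t)|\le4E\Delta_t/\omega+\omega ER_t^2 .
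\]
Both estimates are independent of $\bF_t$, so the left side equals $\sqrt{2/(\pi p)}\,E|\hat\bth_t-\tilde\bth_t|$. The moments $ER_t^2$ and $p^{-2}E|\hat\bth_t-\tilde\bth_t|^4$ are bounded uniformly. Use (\ref{tv}), let $\omega\downarrow0$, and apply H\"older's inequality. This gives
\begin{equation}\label{means}
\lim_{N\to\infty}\limsup_{p\to\infty}\int_0^Tp^{-1}E|\hat\bth_t-\tilde\bth_t|^2\,ds=0,
\end{equation}
which completes Theorem \ref{universal}(i). Theorem \ref{exact}(i) follows from $e_N\to V$ and the identity
\[
E|\bth_t-\tilde\bth_t|^2=E|\bth_t-\hat\bth_t|^2+E|\hat\bth_t-\tilde\bth_t|^2.
\]

\subsection*{Predictive distributions}

The $L^1$ distance from $\pi_t$ to $q_{e_N(s)}(\cdot-\bF_t'\tilde\bth_t)$ is at most $2\Delta_t+o(1)$. For bounded $v$, the map $(x,v)\mapsto q_v(\cdot-x)$ is uniformly continuous in $L^1$. So (\ref{tv}), (\ref{means}) and $e_N\to V$ prove Theorem \ref{exact}(ii).

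Let $Q_v$ be the distribution function of $q_v$. Given $\bbeta$ and the earlier blocks, the forecast errors of block $k$ are independent. Their empirical distribution function thus converges uniformly, in probability, to $h^{-1}\int_{I_k}Q_{e_N(x)}\,dx$. For $s\in I_{k+1}$, consider the uniform distance between this limit and $Q_{e_N(s)}$. Its integral over $s\in(h,T)$ tends to zero as $N\to\infty$, because $e_N\to V$ in $L^1$ and translation is continuous in $L^1$. The first block contributes at most $h$.

With (\ref{tv}), this shows that the expected Kolmogorov distance between the reported distribution and $\pi_t$, integrated over $s$, vanishes as $p\to\infty$ and then $N\to\infty$. Since $\pi_t$ has no atoms, that distance bounds the calibration error at every $\tau$. This proves Theorem \ref{universal}(ii). \qed

\begin{thebibliography}{99}\small
\bibitem{ALGV} G. Arpino, X. Liu, J. Gontarek and R. Venkataramanan. Inferring change points in high-dimensional regression via approximate message passing. arXiv:2404.07864.
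\bibitem{BKMMZ} J. Barbier, F. Krzakala, N. Macris, L. Miolane and L. Zdeborov\'a. Optimal errors and phase transitions in high-dimensional generalized linear models. \emph{Proc. Natl. Acad. Sci.} 116, 2019.
\bibitem{BBEY} D. Bean, P. Bickel, N. El Karoui and B. Yu. Optimal M-estimation in high-dimensional regression. \emph{Proc. Natl. Acad. Sci.} 110, 2013.
\bibitem{BBL} T. Bengtsson, P. Bickel and B. Li. Curse-of-dimensionality revisited: collapse of the particle filter in very large scale systems. \emph{IMS Collections} 2, 2008.
\bibitem{BN} H. Berestycki and L. Nirenberg. On the method of moving planes and the sliding method. \emph{Bol. Soc. Brasil. Mat.} 22, 1991.
\bibitem{DJM} D. Donoho, A. Javanmard and A. Montanari. Information-theoretically optimal compressed sensing via spatial coupling and approximate message passing. \emph{IEEE Trans. Inform. Theory} 59, 2013.
\bibitem{DM} D. Donoho and A. Montanari. High dimensional robust M-estimation: asymptotic variance via approximate message passing. \emph{Probab. Theory Related Fields} 166, 2016.
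\bibitem{Dun} T. Duncan. On the calculation of mutual information. \emph{SIAM J. Appl. Math.} 19, 1970.
\bibitem{EM} B. Efron and C. Morris. Empirical Bayes on vector observations: an extension of Stein's method. \emph{Biometrika} 59, 1972.
\bibitem{GB} C. Gerbelot and R. Berthier. Graph-based approximate message passing iterations. \emph{Inf. Inference} 12, 2023.
\bibitem{Gog} E. Goggin. Convergence of filters with applications to the Kalman--Bucy case. \emph{IEEE Trans. Inform. Theory} 38, 1992.
\bibitem{GMB} K. Gon\c{c}alves, H. Migon and L. Bastos. Dynamic quantile linear models: a Bayesian approach. arXiv:1711.00162.
\bibitem{GSV} D. Guo, S. Shamai and S. Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Trans. Inform. Theory} 51, 2005.
\bibitem{Hyv} A. Hyv\"arinen. Estimation of non-normalized statistical models by score matching. \emph{J. Mach. Learn. Res.} 6, 2005.
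\bibitem{JM} A. Javanmard and A. Montanari. State evolution for general approximate message passing algorithms, with applications to spatial coupling. \emph{Inf. Inference} 2, 2013.
\bibitem{Kor} D. Korobilis. High-dimensional macroeconomic forecasting using message passing algorithms. arXiv:2004.11485.
\bibitem{KRU} S. Kudekar, T. Richardson and R. Urbanke. Threshold saturation via spatial coupling. \emph{IEEE Trans. Inform. Theory} 57, 2011.
\bibitem{MKTZ} A. Manoel, F. Krzakala, E. Tramel and L. Zdeborov\'a. Streaming Bayesian inference: theoretical limits and mini-batch approximate message-passing. arXiv:1706.00705.
\bibitem{Mas} C. Masreliez. Approximate non-Gaussian filtering with linear state and observation relations. \emph{IEEE Trans. Automat. Control} 20, 1975.
\bibitem{MT} A. Montanari and D. Tse. Analysis of belief propagation for non-linear problems: the example of CDMA. \emph{IEEE Information Theory Workshop}, 2006.
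\bibitem{Ran} S. Rangan. Generalized approximate message passing for estimation with random linear mixing. \emph{IEEE Int. Symp. Inform. Theory}, 2011.
\bibitem{RvH} P. Rebeschini and R. van Handel. Can local particle filters beat the curse of dimensionality? \emph{Ann. Appl. Probab.} 25, 2015.
\bibitem{TLB} D. Tieplova, S. Lahiry and J. Barbier. Information-theoretic limits and approximate message-passing for high-dimensional time series. arXiv:2501.13625.
\bibitem{WZF} T. Wang, X. Zhong and Z. Fan. Universality of approximate message passing algorithms and tensor networks. \emph{Ann. Appl. Probab.} 34, 2024.
\bibitem{WHM} M. West, P. J. Harrison and H. Migon. Dynamic generalized linear models and Bayesian forecasting. \emph{J. Amer. Statist. Assoc.} 80, 1985.
\bibitem{YJ} M. Yovits and J. Jackson. Linear filter optimization with game theory considerations. \emph{IRE National Convention Record}, 1955.
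\bibitem{YM} K. Yu and R. Moyeed. Bayesian quantile regression. \emph{Statist. Probab. Lett.} 54, 2001.
\bibitem{ZS} J. Ziniel and P. Schniter. Dynamic compressive sensing of time-varying signals via approximate message passing. \emph{IEEE Trans. Signal Process.} 61, 2013.
\end{thebibliography}

\end{document}
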